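# EXPONENTIAL MIXING FOR DAMPED STOCHASTIC WAVE MAPS

Claude

*Autonomous unpublished manuscript*

Wave maps from the circle into a compact Riemannian manifold are studied under a linear damping and a nondegenerate noise that is white in time and regular in space. For an arbitrary target, each free homotopy class is shown to carry at most one invariant measure. If the target has positive Ricci curvature or nonpositive sectional curvature, each class carries exactly one, and it attracts all solutions in the class at an exponential rate. No relation between the damping and the size of the noise is needed. In positive curvature the noiseless equation has equilibria of arbitrarily large energy, and the long-time bounds are produced by the noise. Two examples are given.

**1. Introduction.** A wave map describes a vibrating string confined to a Riemannian manifold $N$. For a closed string subject to friction and a random force, the equation of motion is

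$$D_t\partial_t\phi-D_x\partial_x\phi+\gamma\,\partial_t\phi=P(\phi)\dot W(x,t),\qquad x\in\mathbb T=\mathbb R/2\pi\mathbb Z. \tag{1.1}$$

Here $N$ is a compact submanifold of $\mathbb R^q$, $D_t$ and $D_x$ are covariant derivatives, and $\gamma>0$. The matrix $P(p)$ is the orthogonal projection onto $T_pN$, and $W$ is an $\mathbb R^q$-valued Wiener random field. We ask whether (1.1) has a statistical equilibrium, whether it is unique, and how fast it is approached.

For a semilinear wave equation one usually begins by adding a small multiple of $\int\phi\,\partial_t\phi$ to the energy. The modified energy decays exponentially, up to a constant. A simple example shows that no such estimate is available for (1.1). Let $N=S^2$ and $W=0$. For every integer $j$, the great circle

$$\phi_j(x)=(\cos jx,\sin jx,0)$$

is an equilibrium with energy $2\pi j^2$, so there is no bounded absorbing set. However, a small displacement $z$ out of the plane of $\phi_j$ satisfies, to first order,

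$$z_{tt}-z_{xx}+\gamma z_t=j^2z,$$

and its mean grows at a rate close to $j$. One may therefore hope that noise sets a long string in motion, after which friction removes energy from it. We prove this for every target of positive Ricci curvature.

Global strong solutions of stochastic wave maps in one space dimension were constructed by Brzeźniak and Ondreját [6]. Ergodic properties were studied by Baňas, Brzeźniak, Neklyudov, Ondreját and Prohl [1] for solutions into $S^2$ that do not depend on $x$, in which case the equation is finite-dimensional. Brzeźniak and Jendrej [5] and Bringmann [4] treat Gibbs measures for the equation without damping or forcing, and Cerrai and Xie [8] treat a parabolic scaling limit. Coron, Krieger and Xiang [10] proved that controllability of wave maps on the circle is equivalent to homotopy, and that damped solutions come arbitrarily close to a closed geodesic. They ask whether such results lead to statistical properties of random geometric equations. For flat-valued semilinear waves, invariant measures and mixing are well studied; see [2, 9, 14, 15]. Those works rest on a dissipative estimate for the noiseless equation. To our knowledge, existence and uniqueness of an invariant measure for (1.1) were not known for any curved target.

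Several of our tools are borrowed. The pseudo energy is used in the form given by Chow [9], and the separation of normal and tangential terms follows Struwe [16]. We pass from linear to nonlinear instability through the dominant eigenvalue, as in Guo and Strauss [12]. Coupling by a feedback and Girsanov's theorem comes from [7, 11], and the final step is the weak Harris argument of Hairer, Mattingly and Scheutzow [13].

**2. Summary of results.** Section 3 contains the hypotheses on the noise, called Conditions A, and the basic estimates. These hold for every compact target.

In Section 4 we assume that $N$ has positive Ricci curvature or nonpositive sectional curvature. Theorem 4.2 shows that a solution of high energy dissipates a large amount in unit time, with probability close to one. The main step is Lemma 4.1. It says that two noise paths which differ in an unstable direction cannot both keep a long string nearly at rest, unless they are extremely close. From this we obtain a Lyapunov function in Theorem 5.1.

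In Section 6 we show that nearby solutions can be coupled so as to approach each other, and that a given loop is accessible from its whole homotopy class. No curvature assumption is used there.

The main results are in Section 7. By Theorem 7.1, each homotopy class carries at most one invariant measure, for every compact $N$. By Theorem 7.2, under either curvature condition this measure exists and is exponentially mixing. Examples follow in Section 8, and the solution map is constructed in the Appendix.

We do not settle existence for targets that satisfy neither curvature condition. Nor do we treat damping or forcing that is localized in space, as it is in [10].

**3. Solutions and energy estimates.** Let $N\subset\mathbb R^q$ be a smooth, compact, connected submanifold without boundary, of dimension $n$. Let $\varpi$ be the nearest point projection onto $N$. It is defined near $N$, and we extend it to a smooth map of compact support. Set $P=\nabla\varpi$ and $A=\nabla^2\varpi$. On $N$, $P$ is the tangential projection, and the restriction of $A$ to tangent vectors is the second fundamental form.

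We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the $L^2$ norm and inner product, and $\mathcal H^s=H^s\times H^{s-1}$. The state space is

$$\mathcal X=\{u=(\phi,v)\in\mathcal H^2:\ \phi(x)\in N,\ v(x)\in T_{\phi(x)}N\ \text{ for all }x\}.$$

For a free homotopy class $\alpha$ of loops, $\mathcal X_\alpha$ is the open and closed subset on which $\phi\in\alpha$.

Let $\{e_j\}$ be the trigonometric orthonormal basis of $L^2(\mathbb T;\mathbb R^q)$, with $-e_j''=\omega_j^2e_j$ and $\omega_j\ge0$. Let $W=\sum_j\sigma_j\beta_j(t)e_j$, where the $\beta_j$ are independent standard Brownian motions. The following *Conditions A* are assumed throughout.

(A1) $\sum_j(1+\omega_j)^4\sigma_j^2<\infty$.

(A2) $\sigma_j\ge c(1+\omega_j)^{-m}$ for some $c,m>0$.

Put $\Sigma=\sum_j\sigma_j^2$ and $|h|_\sigma^2=\sum_j\sigma_j^{-2}\langle h,e_j\rangle^2$. Constants $c,C>0$ may depend on $N$, $\gamma$, $\{\sigma_j\}$ and $\alpha$.

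With the normal vector $\mathbf n=A(\phi)(v,v)-A(\phi)(\phi_x,\phi_x)$, equation (1.1) becomes

$$d\phi=v\,dt,\qquad dv=(\phi_{xx}+\mathbf n-\gamma v)\,dt+P(\phi)\,dW. \tag{3.1}$$

Since $P(\phi)$ is differentiable in time, this is equivalent to

$$\phi_t=v,\qquad \partial_t\big(v-P(\phi)W\big)=\phi_{xx}+\mathbf n-\gamma v-\nabla P(\phi)[v]W. \tag{3.2}$$

Equation (3.2) makes sense for every continuous path $W$. It is unchanged when a function of $x$ alone is added to $W$.

LEMMA 3.1 (Solution map). *For $u_0\in\mathcal X_\alpha$ and $W\in C([0,\infty);H^2)$ with $W(0)=0$, equation (3.2) has a unique solution $u=\Phi(u_0,W)\in C([0,\infty);\mathcal X_\alpha)$. For $3/2<s\le2$, the map $\Phi$ is continuous from $(\mathcal X,\mathcal H^s)\times C([0,T];H^2)$ into $C([0,T];\mathcal H^s)$.*

The proof is in the Appendix. Thus (3.1) defines a Markov semigroup $\mathcal P_t$ on $\mathcal X$, which is Feller for each of these topologies. Define

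$$E=\|v\|^2+\|\phi_x\|^2,\qquad a=v+\phi_x,\quad b=v-\phi_x,\qquad B=\max(\|a\|_\infty,\|b\|_\infty).$$

Then $|v|,|\phi_x|\le B$ and $E\le2\pi B^2$. A subscript $0$ on $E$ or $B$ denotes the initial value. The Itô formulas for quadratic functionals used below are justified by projecting onto finitely many modes, as in [9], Lemma 3.1.

LEMMA 3.2 (Energy inequality). *Let $M_t=2\int_0^t\langle v,dW\rangle$ and $\Xi=\sup_{t\ge0}\big(M_t-\gamma\int_0^t\|v\|^2ds\big)$. Then $\mathbb P(\Xi>r)\le e^{-\gamma r/2\Sigma}$, and*

$$E_0+M_t-2\gamma\int_0^t\|v\|^2ds\ \le\ E(t)\ \le\ E_0+\Sigma t+\Xi-\gamma\int_0^t\|v\|^2ds. \tag{3.3}$$

PROOF. Since $\mathbf n\cdot v=0$,

$$dE=\Big(-2\gamma\|v\|^2+\sum_j\sigma_j^2\|P(\phi)e_j\|^2\Big)dt+dM,$$

which gives (3.3). The quadratic variation of $M$ is at most $4\Sigma\int_0^t\|v\|^2ds$. The tail bound is the exponential martingale inequality. □

LEMMA 3.3 (Uniform estimate). *For $T\ge1$ let $w_T=\sup_{t\le T}\|W(t)\|_{C^1}$ and $\Theta_T=C(1+w_T)^2(T+\Xi)^{1/2}$, with $C\ge 1$ large enough. Then*

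$$B(t)\le e^{-\gamma t/2}B_0+\Theta_T(1+E_0)^{1/2},\qquad 0\le t\le T. \tag{3.4}$$

*Moreover $\|\Theta_T\|_{L^p(\Omega)}\le C_pT^{3/2}$ for every $p<\infty$.*

PROOF. By (3.2), the tangent field $a^\circ=a-P(\phi)W$ satisfies

$$(\partial_t-\partial_x)a^\circ=\mathbf n-\tfrac\gamma2(a+b)-\nabla P(\phi)[b]W+P(\phi)W_x.$$

Take the scalar product with $a^\circ$, which removes $\mathbf n$, and integrate along a characteristic. For $t\le1$ and $w=w_1$ we get

$$|a(t,x)|\le e^{-\gamma t/2}|a(0,x+t)|+Cw+C(1+w)\int_0^t|b(s,x+t-s)|\,ds. \tag{3.5}$$

The same inequality holds with $a,b$ interchanged and the direction of $x$ reversed. Hence $b^*(x)=\sup_{s\le1}|b(s,x+s)|$ satisfies

$$\|b^*\|\le C(1+w)\big(1+\sup_{s\le1}E(s)\big)^{1/2}.$$

The integral in (3.5) is at most $\int_0^1b^*(x+t-2s)\,ds\le C\|b^*\|$. By symmetry,

$$B(t)\le e^{-\gamma t/2}B_0+C(1+w)^2\big(1+\sup_{s\le1}E(s)\big)^{1/2},\qquad t\le 1.$$

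Iterating over intervals of length at most one and using (3.3) proves (3.4). The moment bound follows from (A1) and Lemma 3.2. □

Set $\lambda=\gamma/2$. We apply the pseudo energy of [9], (3.18), to the derivative of the solution:

$$F=\|\phi_{xx}\|^2+\|v_x+\lambda\phi_x\|^2.$$

LEMMA 3.4 (Exponential estimate). *For $t\le T$ we have $\mathbb EF(t)\le e^{-\gamma t/2}F(0)+C_T(1+B_0)^6$.*

PROOF. With $z=v_x+\lambda\phi_x$, the drift of $F$ equals

$$-\gamma F+2\langle z,\lambda^2\phi_x+\mathbf n_x\rangle+\sum_j\sigma_j^2\|\partial_x(P(\phi)e_j)\|^2.$$

Differentiating $P\mathbf n=0$ and $Pv=v$ gives $|P\mathbf n_x|\le CB^3$ and $|(I-P)z|\le CB^2$. Also $|\mathbf n_x|\le C(B^3+B|v_x|+B|\phi_{xx}|)$. Therefore

$$|\langle z,\mathbf n_x\rangle|\le CB^3F^{1/2}+C(1+B)^5,$$

and the drift is at most $-\lambda F+C(1+B)^6$. Localization and Lemma 3.3 finish the proof. □

**4. Dissipation at high energy.** By *Condition G* we mean that one of the following holds.

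(G1) $N$ has positive Ricci curvature.

(G2) $N$ has nonpositive sectional curvature.

Let $k$ be large, let $\eta>0$ be small, and put $L=k^\eta$, $\varepsilon=k^{-1/2}$ and $J=[-1,L+1]$. A *window* is a time interval $t_*+k^{-1}J\subset[0,1]$. On it we use the variables $s=k(t-t_*)\in J$ and $y=kx\in\mathbb R/2\pi k\mathbb Z$. Until the end of the proof of Lemma 4.1, norms and $\mathbf n$ refer to these variables. With $Z=k^{-1}(W-W(t_*))$, equation (3.2) reads

$$\partial_s\big(\phi_s-P(\phi)Z\big)=\phi_{yy}+\mathbf n-\gamma k^{-1}\phi_s-\nabla P(\phi)[\phi_s]Z. \tag{4.1}$$

We call the window *quiet* if, for all $s\in J$,

$$|\phi_s|,|\phi_y|\le L,\qquad |Z|,|Z_y|\le L/k,\qquad\|\phi_s\|^2+\|\phi_y\|^2\ge k/2, \tag{4.2}$$

and if in addition

$$\int_J\|\phi_s\|^2ds\le L^2/k. \tag{4.3}$$

LEMMA 4.1 (Quiet windows are rare). *Assume* (G1). *If $\eta$ is small enough, then for all large $k$, all $u_0$ and all $t_*$, the window is quiet with probability at most $Ck^{2m+2}e^{-cL}$.*

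PROOF. We write $f\preceq g$ if $f\le L^pg$ for all large $k$, where $p$ is a numerical constant independent of $\eta$. Only finitely many such $p$ occur, and we fix $\eta$ so that $L^p\le k^{1/10}$ for all of them. In Steps 1–4 the window is assumed to be quiet.

*Step* 1. *A reference curve.* Fix $0\le\chi_0\in C_c^\infty(-1,0)$ with integral one, and write $\bar f=\int\chi_0f\,ds$. By (4.3), $\|\phi(s)-\bar\phi\|\preceq\varepsilon$ on $J$. This function of $y$ is $2L$-Lipschitz, so $\|\phi(s)-\bar\phi\|_\infty\preceq\varepsilon^{2/3}$.

Averaging (4.1) against $\chi_0$ and integrating by parts in $s$ shows that $\bar\phi\in C^2$ and $|\bar\phi''|\preceq1$. Thus $\psi=\varpi(\bar\phi)$ is a $C^2$ loop in $N$ with $|\psi'|+|\psi''|\preceq1$. It depends only on the noise before time $t_*$.

*Step* 2. *The equation near $\psi$.* The points of $N$ close to $p\in N$ have the form $p+U+G(p,U)$, with $U$ tangent and $G(p,U)$ normal at $p$. For other small $U$, set $G(p,U)=G(p,P(p)U)$. Then $G$ is smooth and vanishes to second order at $U=0$. Put $P_0=P(\psi)$ and write

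$$\phi=\psi+U+g,\qquad U=P_0(\phi-\psi),\qquad g=G(\psi,U).$$

Since $\bar\phi-\psi$ is normal at $\psi$, we have $\bar U=0$. Furthermore,

$$\|U\|\preceq\varepsilon,\qquad\|U\|_\infty\preceq\varepsilon^{2/3},\qquad|U_s|+|U_y|\preceq1. \tag{4.4}$$

Define a symmetric operator $S(y)$ on $T_{\psi(y)}N$ by $SY\cdot Y=-A(\psi',\psi')\cdot A(Y,Y)$. Let $\mathcal LY=-P_0Y_{yy}+SY$. This is the self-adjoint operator on tangent fields along $\psi$ whose quadratic form is

$$\mathcal I(Y)=\|Y_y\|^2+\langle SY,Y\rangle=\int\big(|D_yY|^2-R(Y,\psi')\psi'\cdot Y\big)\,dy. \tag{4.5}$$

Here $R$ is the curvature tensor, and the second equality is the Gauss equation.

Apply $P_0$ to (4.1). We use $P(\phi)\mathbf n=0$ and the identity $P_0g_{yy}=-2P_0'g_y-P_0''g$, which follows from $P_0g=0$. The result is

$$\partial_s\big(U_s-P_0P(\phi)Z\big)+\mathcal LU=P_0\psi''+\mathcal N+\mathcal R, \tag{4.6}$$

where

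$$\begin{aligned}\mathcal N&=SU-P_0\big(P(\phi)-P_0\big)\mathbf n-2P_0'g_y-P_0''g,\\ \mathcal R&=-\gamma k^{-1}U_s-P_0\nabla P(\phi)[\phi_s]Z.\end{aligned}$$

Each of $P(\phi)-P_0$, $g_y$ and $g$ contains a factor $U$. Hence

$$\mathcal N=\mathcal M(y,U,U_s,U_y)\,U.$$

The operator $\mathcal M$ is a smooth function of $(\psi,U)$ and a polynomial of bounded degree in $(\psi',\psi'',U_s,U_y)$. On the range allowed by (4.4), its Lipschitz constant in $(U,U_s,U_y)$ is therefore $\preceq1$.

At $(U,U_s,U_y)=0$ we have $\mathbf n=-A(\psi',\psi')$. Weingarten's identity states that $\nabla P[Y_1]\xi\cdot Y_2=\xi\cdot A(Y_1,Y_2)$ for normal $\xi$ and tangent $Y_1,Y_2$. It shows that the first two terms of $\mathcal N$ cancel to first order. The other two are of second order. Thus $\mathcal M(y,0,0,0)=0$.

*Step* 3. *Smallness in energy.* The norms $\|\mathcal N\|$, $\|\mathcal R\|$ and $\|Z\|$ are all $\preceq\varepsilon$. Average (4.6) against $\chi_0$. Since $\mathcal L\bar U=0$, we obtain $\|P_0\psi''\|\preceq\varepsilon$.

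Next test (4.6) with $\chi(s)U$, where $\chi\ge0$ is a cutoff supported in $J$ and equal to one on $[0,L]$. By (4.3) and (4.4), $\int\chi\,\mathcal I(U)\,ds\preceq\varepsilon^2$. Consequently

$$\int_0^L\varrho(s)\,ds\preceq\varepsilon,\qquad\text{where }\varrho=\|U\|_{H^1}+\|U_s\|. \tag{4.7}$$

*Step* 4. *An unstable mode.* We have $\|\phi_s\|+\|\phi_y-\psi'\|\preceq\varrho$. So (4.7) and the last inequality in (4.2) give $\|\psi'\|^2\ge k/4$.

We now use test fields as in the proof of Myers' theorem. Multiply a parallel orthonormal frame along $\psi|_{[0,2\pi k]}$ by $\sin(y/2k)$, and one along $\psi|_{[-\pi k,\pi k]}$ by $\cos(y/2k)$. This gives $2n$ periodic $H^1$ fields $Y_i$ with

$$\sum_i\|Y_i\|^2=2\pi kn,\qquad\sum_i\mathcal I(Y_i)=\frac{n\pi}{2k}-\int\operatorname{Ric}(\psi',\psi')\,dy\le-ck.$$

Hence the lowest eigenvalue of $\mathcal L$ is $-\nu^2$, where $c\le\nu\preceq1$. Let $X$ be a corresponding eigenfunction with $\|X\|=1$. Then $\|X_y\|\preceq1$. Let $X_*$ be the Fourier truncation of the $\mathbb R^q$-valued function $X$ to $y$-frequencies at most $k$. Then $\|X-X_*\|\preceq k^{-1}$.

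*Step* 5. *Two noise paths.* Let $H(s,y)=\min(s_+,1)X_*(y)$. We claim that if $Z$ and $Z+rH$ both make the window quiet, then

$$|r|\le ke^{-cL}. \tag{4.8}$$

Mark the second solution by a tilde. The two solutions agree for $s\le0$, so they have the same $\psi$. The second one solves (4.1) with the path $Z$ and the additional force $rP(\tilde\phi)X_*1_{[0,1]}(s)$. Put

$$Y=\tilde U-U,\qquad f_1=P_0\big(P(\tilde\phi)-P(\phi)\big)Z,\qquad Y^\circ=Y_s-f_1.$$

Subtracting the two equations (4.6) gives

$$Y_s=Y^\circ+f_1,\qquad Y_s^\circ+\mathcal LY=rX1_{[0,1]}+f_2,\qquad Y(0)=Y^\circ(0)=0.$$

Here

$$f_2=\tilde{\mathcal N}-\mathcal N+\tilde{\mathcal R}-\mathcal R+r\big(P_0P(\tilde\phi)X_*-X\big)1_{[0,1]},$$

and both $\mathcal R$ and $\tilde{\mathcal R}$ are formed with $Z$.

Let $\mathcal Y=\|Y\|_{H^1}+\|Y^\circ\|$. Then $\|f_1\|_{H^1}\preceq k^{-1}\mathcal Y$, and hence $\|Y_s\|\preceq\mathcal Y$. Write $\tilde{\mathcal N}-\mathcal N=\tilde{\mathcal M}Y+(\tilde{\mathcal M}-\mathcal M)U$, and use the inequality $\|\cdot\|_\infty\le C\|\cdot\|_{H^1}$ for $Y$ and $U$. Together with Steps 1, 2 and 4, this gives

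$$\|f_1\|_{H^1}+\|f_2\|\preceq(\varrho+\tilde\varrho+k^{-1})\mathcal Y+\varepsilon^{2/3}|r|1_{[0,1]}. \tag{4.9}$$

The norms $\|Y\|_{H^1}$ and $\|(\mathcal L+\nu^2+1)^{1/2}Y\|$ are comparable in the sense of $\preceq$. By the spectral theorem, the propagator of $Y_{ss}+\mathcal LY=0$ therefore has norm $\preceq e^{\nu s}$ on $H^1\times L^2$ for $0\le s\le L$. Let $\mathcal Y^*=\sup_{[0,L]}e^{-\nu s}\mathcal Y(s)$. Duhamel's formula, (4.7) and (4.9) give $\mathcal Y^*\preceq|r|+\varepsilon\mathcal Y^*$. Thus $\mathcal Y^*\preceq|r|$.

The unstable coordinate $\xi=\langle Y^\circ+\nu Y,X\rangle$ satisfies

$$\xi'=\nu\xi+r1_{[0,1]}+\langle f_2+\nu f_1,X\rangle.$$

Using (4.7) and (4.9) once more, we find

$$\Big|e^{-\nu L}\xi(L)-r\int_0^1e^{-\nu s}ds\Big|\preceq\varepsilon^{2/3}|r|.$$

The integral is at least $(1+\nu)^{-1}$, so $|r|\preceq e^{-\nu L}|\xi(L)|$. The pointwise bounds (4.2) and (4.4) give $|\xi(L)|\preceq k^{1/2}$. This proves (4.8).

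*Step* 6. *Probability.* Condition on the noise before $t_*$. We may suppose that some continuation makes the window quiet. Then $\psi$ is determined, and we fix $X$ as in Step 4.

In the original variables, $H$ corresponds to the shift $\mathbf h(t,x)=kH(k(t-t_*),kx)$ of $W$. It involves only frequencies $\omega_j\le k^2$. By (A2), its Cameron–Martin norm $\ell=(\int|\partial_t\mathbf h|_\sigma^2\,dt)^{1/2}$ is at most $Ck^{2m+1}$.

Decompose the noise increments after $t_*$ as $W^\perp+\zeta\mathbf h/\ell$, where $\zeta$ is standard normal and independent of $W^\perp$. For fixed $W^\perp$, the values of $\zeta$ that make the window quiet form a set of diameter at most $\ell ke^{-cL}$, by (4.8). The lemma follows. □

We return to the original variables and put $\mathcal D=\int_0^1\|v\|^2dt$.

THEOREM 4.2 (Dissipation). *Assume Condition G and fix a class $\alpha$. There is $\eta>0$ such that, for every $K>0$,*

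$$\mathbb P(\mathcal D\le K)\to0\qquad\text{as }k\to\infty,$$

*uniformly over $u_0\in\mathcal X_\alpha$ with $E_0=k^2$ and $B_0\le k^{1+\eta/2}$.*

PROOF. Let

$$\Omega_K=\Big\{\mathcal D\le K,\ \ \Xi+w_1\le\log k,\ \ \sup_{t\le1}|M_t|\le k\Big\}.$$

The probability that $\mathcal D\le K$ and $\sup_{t\le1}|M_t|>k$ is at most $2e^{-k^2/8\Sigma K}$. So it suffices to show that $\mathbb P(\Omega_K)\to0$. On $\Omega_K$, for large $k$, Lemmas 3.2 and 3.3 give

$$k^2/2\le E(t)\le2k^2,\qquad B(t)\le k^{1+\eta},\qquad 0\le t\le1.$$

*Case* (G1). Choose between $k/2L$ and $k$ disjoint windows. By Lemma 4.1, the probability that at least one is quiet tends to zero. On $\Omega_K$, every window satisfies (4.2). The integral in (4.3) equals the integral of $\|v\|^2$ over the window in the original variables. If no window is quiet, then

$$\mathcal D\ge\frac{k}{2L}\cdot\frac{L^2}{k}=\frac L2,$$

which exceeds $K$ for large $k$.

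*Case* (G2). We use the standard convexity properties of the universal cover; see [3], Chapter II.6. Fix a smooth loop $\phi_*\in\alpha$ and a lift with $\hat\phi_*(x+2\pi)=\mathfrak g\hat\phi_*(x)$, where $\mathfrak g$ is a deck transformation. The function $f(p)=\operatorname{dist}(p,\mathfrak gp)$ is convex and invariant under the centralizer of $\mathfrak g$. Let $O$ be the orbit of $p_0=\hat\phi_*(0)$ under this centralizer.

The set $\{f\le f(p_0)+1\}$ lies within a bounded distance $R_0$ of $O$. Indeed, write one of its points as $\mathfrak hp'$, with $\mathfrak h$ a deck transformation and $p'$ in a compact fundamental domain. Then $\mathfrak h^{-1}\mathfrak g\mathfrak h$ moves $p'$ by a bounded amount, so it lies in a finite set. Hence $\mathfrak h$ lies in one of finitely many cosets of the centralizer.

Convexity of $f$ along a shortest geodesic from $O$ to $p$ now gives

$$\operatorname{dist}(p,O)\le(R_0+1)(1+f(p)).$$

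The loop $\phi(0,\cdot)$ has length at most $Ck$. It therefore has a lift $\hat\phi$, equivariant under the same $\mathfrak g$, within distance $Ck$ of $\hat\phi_*$. On $\Omega_K$ this bound persists for $t\le1$. The reason is that the mean in $x$ of the distance changes by at most $C\sqrt K$, while its oscillation in $x$ is at most $Ck$.

Let $X(t,x)$ be the final velocity of the geodesic, parametrized on $[0,1]$, from $\hat\phi_*(x)$ to $\hat\phi(t,x)$. We regard it as a periodic tangent field along $\phi$. Then $|X|\le Ck$, and Hessian comparison gives $|X_t|\le Ck|v|$. The squared length of a Jacobi field is convex, so

$$X_x\cdot\phi_x\ge\tfrac12\big(|\phi_x|^2-|\phi_*'|^2\big).$$

Test (3.2) with $\chi(t)X$, where $\chi\in C_c^\infty(0,1)$ is nonnegative and nonzero. On $\Omega_K$ we obtain

$$ck^2-C(1+K)\le\int\chi\langle\phi_x,X_x\rangle\,dt\le Ck(1+w_1)(1+\mathcal D)\le Ck(1+\log k)(1+K).$$

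This is impossible for large $k$, so $\Omega_K$ is a null event. □

**5. Bounded solutions.** Put $\varkappa=\gamma/8\Sigma$ and $V_1=e^{\varkappa E}(1+B)^6$.

THEOREM 5.1 (Lyapunov function). *Assume Condition G and fix $\alpha$. For every sufficiently large $T$ there are $c_T,K_0>0$ such that $V=V_1+c_TF$ satisfies*

$$\mathcal P_TV\le\tfrac12V+K_0,\qquad\sup_{t\le T}\mathcal P_tV\le C_TV\qquad\text{on }\mathcal X_\alpha. \tag{5.1}$$

PROOF. Let $R_T=e^{\varkappa(\Sigma T+\Xi)}$. By Lemma 3.2, $\mathbb ER_T\le\frac43e^{\gamma T/8}$ and $\mathbb ER_T^2\le2e^{\gamma T/4}$. Let $\iota=(1+E_0)^{1/2}/(1+B_0)$, which is bounded. From (3.3) and (3.4),

$$\frac{V_1(u(T))}{V_1(u_0)}\le R_T\,e^{-\varkappa\gamma\mathcal D}\big(e^{-\gamma T/2}+2\iota\,\Theta_T\big)^6.$$

By Hölder's inequality,

$$\frac{\mathcal P_TV_1(u_0)}{V_1(u_0)}\le43e^{-2\gamma T}+C_T\,\iota^6\big(\mathbb Ee^{-4\varkappa\gamma\mathcal D}\big)^{1/4}. \tag{5.2}$$

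The last term tends to zero uniformly as $B_0\to\infty$. To see this, put $k=E_0^{1/2}$. If $B_0>k^{1+\eta/2}$, then $\iota\to0$. Otherwise $k\to\infty$, and Theorem 4.2 applies.

For large $T$, (5.2) therefore gives $\mathcal P_TV_1\le\frac14V_1+K_0$. By Lemma 3.4, $\mathcal P_TF\le\frac12F+C_TV_1$. The choice $c_T=1/(4C_T)$ proves the first inequality in (5.1). The second follows directly from Lemmas 3.2–3.4. □

**6. Coupling of solutions.** No curvature condition is assumed in this section. For $u,\tilde u\in\mathcal X$ and $\Lambda\ge1$, put

$$\delta=\tilde\phi-\phi,\qquad z=\tilde v-v+\lambda\delta,\qquad\mathcal E_\Lambda=\|\delta_x\|^2+\|z\|^2+\Lambda\|\delta\|^2.$$

Let $p_0=4m+1$, and let $K,K_1\ge1$ be constants to be chosen. Define

$$\theta(u,\tilde u)=\Lambda^{p_0}\mathcal E_\Lambda\quad\text{with }\Lambda=K(1+B(u))^4,$$

$$d(u,\tilde u)=\min\big\{1,\ K_1\theta(u,\tilde u)^{1/8},\ K_1\theta(\tilde u,u)^{1/8}\big\}.$$

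The function $d$ is symmetric, vanishes only on the diagonal, and is continuous in the $\mathcal H^{7/4}$ topology. For probability measures $\mu,\mu'$, let $\mathcal W_d(\mu,\mu')$ be the infimum of $\int d$ over all their couplings.

LEMMA 6.1 (Contraction). *For a suitable $K$ and every sufficiently large $T$, there is $K_1$ such that*

$$\mathcal W_d\big(\mathcal P_T(u_0,\cdot),\mathcal P_T(\tilde u_0,\cdot)\big)\le\tfrac12d(u_0,\tilde u_0)\qquad\text{whenever }d(u_0,\tilde u_0)<1.$$

PROOF. Take $K_1\ge K^{1/4}$. By symmetry we may assume that $d(u_0,\tilde u_0)=K_1\theta_0^{1/8}$, where $\theta_0=\theta(u_0,\tilde u_0)\in(0,K^{-2})$. Let $u=\Phi(u_0,W)$, and put

$$\Lambda(t)=K\sup_{s\le t}\big(1+B(u(s))\big)^4.$$

Let $\tilde u$ start from $\tilde u_0$ and solve (3.1) with $dW$ replaced by $dW+h\,dt$, where

$$h=-\Lambda\,\Pi_{\Lambda^2}\delta\;1_{\{t<\tau\}},\qquad\tau=T\wedge\inf\{t:\Lambda^{p_0}\mathcal E\ge\theta_0^{1/2}\}.$$

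Here $\mathcal E=\mathcal E_{\Lambda(t)}$, and $\Pi_M$ is the projection onto frequencies at most $M$. The feedback is Lipschitz and bounded in $H^2$ along each path. So $\tilde u$ exists as in Lemma 3.1, is adapted, and equals $\Phi(\tilde u_0,W+\int h\,dt)$. For $t\le\tau$ we have $\Lambda\mathcal E\le K^{-1}$.

Write $P=P(\phi)$ and $\tilde P=P(\tilde\phi)$. Up to the differential of a local martingale,

$$\begin{aligned}d\mathcal E={}&-\gamma\mathcal E\,dt+2\big\langle z,\ \lambda^2\delta+(\tilde{\mathbf n}-\mathbf n)+(\tilde Ph+\Lambda\delta)\big\rangle\,dt\\&+\sum_j\sigma_j^2\|(\tilde P-P)e_j\|^2dt+\|\delta\|^2d\Lambda.\end{aligned} \tag{6.1}$$

Put $\bar B=1+B(u)$ and $|\partial\delta|=|\delta_t|+|\delta_x|$. Since $N$ is compact, $|(I-\tilde P)\delta|\le C|\delta|^2$. We also have

$$\tilde P(\tilde{\mathbf n}-\mathbf n)=(P-\tilde P)\mathbf n,\qquad(I-\tilde P)(\tilde v-v)=(\tilde P-P)v,$$

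$$|\tilde{\mathbf n}-\mathbf n|\le C\big(\bar B^2|\delta|+\bar B|\partial\delta|+|\partial\delta|^2\big).$$

Splitting into parts tangent and normal at $\tilde\phi$, we obtain

$$|z\cdot(\tilde{\mathbf n}-\mathbf n)|\le C\bar B^2|\delta||z|+C\bar B|\delta|\big(\bar B^2|\delta|+\bar B|\partial\delta|+|\partial\delta|^2\big).$$

Now $\Lambda\ge K\bar B^4$ and $\|\delta\|_\infty^2+\|\partial\delta\|^2\le C\mathcal E$. Hence the integral of the right side is at most $C(K^{-1/2}+(\Lambda\mathcal E)^{1/2})\mathcal E$. Likewise, for $t<\tau$,

$$\|\tilde Ph+\Lambda\delta\|\le C\Lambda\|\delta\|_\infty\|\delta\|+\Lambda^{-1}\|\delta_x\|\le C\big((\Lambda\mathcal E)^{1/2}+K^{-1}\big)\mathcal E^{1/2}.$$

The term containing $\lambda^2$ and the sum over $j$ in (6.1) are at most $CK^{-1/2}\mathcal E$. Thus, up to time $\tau$, the finite variation part of $d\mathcal E$ is bounded by

$$(-\gamma+CK^{-1/2})\,\mathcal E\,dt+\mathcal E\,d\Lambda/\Lambda.$$

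Fix $K$ so that $CK^{-1/2}\le\gamma/2$. Then $\mathcal Z_t=e^{\gamma t/2}\mathcal E/\Lambda$, stopped at $\tau$, is a nonnegative supermartingale. The maximal inequality gives $\mathbb E\sup_{t\le\tau}(\mathcal Z_t/\mathcal Z_0)^{1/2}\le2$. By Lemma 3.3, $\Lambda(T)/\Lambda(0)\le C\Theta_T^4$. Hence the random variable

$$\Gamma=\big(\Lambda(T)/\Lambda(0)\big)^{p_0+1}\sup_{t\le\tau}\mathcal Z_t/\mathcal Z_0$$

satisfies $\mathbb E\Gamma^{1/4}\le CT^p$ for some $p\ge1$. Moreover,

$$\Lambda^{p_0}\mathcal E\le\Gamma\theta_0e^{-\gamma t/2},\qquad t\le\tau.$$

It follows that $\mathbb P(\tau<T)\le\mathbb P(\Gamma\ge\theta_0^{-1/2})\le CT^p\theta_0^{1/8}$, and that

$$\mathbb E\,d(u(T),\tilde u(T))\le CT^p\theta_0^{1/8}\big(1+K_1e^{-\gamma T/16}\big).$$

By (A2), $|h|_\sigma^2\le C\Lambda^{p_0}\mathcal E\,1_{\{t<\tau\}}\le C\theta_0^{1/2}$. Girsanov's theorem and Pinsker's inequality show that the law of $\tilde u(T)$ is within $CT^{1/2}\theta_0^{1/4}$ of $\mathcal P_T(\tilde u_0,\cdot)$ in total variation. Since $d\le1$, gluing the couplings gives

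$$\mathcal W_d\big(\mathcal P_T(u_0,\cdot),\mathcal P_T(\tilde u_0,\cdot)\big)\le CT^p\big(K_1^{-1}+e^{-\gamma T/16}\big)\,d(u_0,\tilde u_0).$$

It remains to take first $T$ and then $K_1$ large. □

LEMMA 6.2 (Accessibility). *For every $T>0$ and every bounded subset $\mathcal B$ of $\mathcal X_\alpha$ there is $p_*>0$ such that*

$$\mathcal W_d\big(\mathcal P_T(u,\cdot),\mathcal P_T(u',\cdot)\big)\le1-p_*,\qquad u,u'\in\mathcal B.$$

PROOF. Fix a smooth loop $\phi_*\in\alpha$. Let $\mathcal O$ be an $\mathcal H^{7/4}$-open neighborhood of $(\phi_*,0)$ in $\mathcal X_\alpha$ such that $d\le1/2$ on $\mathcal O\times\mathcal O$. Using the independent coupling, it suffices to prove that $\inf_{\mathcal B}\mathcal P_T(\cdot,\mathcal O)>0$.

The closure of $\mathcal B$ in $\mathcal H^{7/4}$ is a compact subset of $\mathcal X_\alpha$. The function $\mathcal P_T(\cdot,\mathcal O)$ is lower semicontinuous on it, by Lemma 3.1. So we need only prove positivity at each $u_0\in\mathcal X_\alpha$.

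Let $\phi^0$ be the solution from $u_0$ with $W=0$. Choose $t_1\in(0,T)$ and a smooth loop $\phi_1$ that is uniformly close to $\phi^0(t)$ for all $t\le t_1$. On $[0,t_1]$ put

$$\phi=\varpi\big(\chi\phi^0+(1-\chi)\phi_1\big),$$

where $\chi(t)\in[0,1]$ is smooth, equals one near $0$, and vanishes near $t_1$. On $[t_1,T]$, continue by a smooth homotopy from $\phi_1$ to $\phi_*$ that is stationary near both ends.

The field $f=\phi_{tt}-\phi_{xx}-\mathbf n+\gamma\phi_t$ is tangent. By the chain rule and the equation for $\phi^0$, it belongs to $C([0,T];H^1)$. Thus the force $P(\phi)f$ steers $u_0$ to $(\phi_*,0)$.

Solutions depend continuously on such a force. So a smooth $f'$ close to $f$ steers $u_0$ into $\mathcal O$, which means that $\Phi(u_0,\int f'dt)(T)\in\mathcal O$. Finally, $\Phi$ is continuous in $W$, and by (A2) the law of $W$ has full support among $H^2$-valued paths starting at zero. □

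**7. Invariant measures.** We use two standard facts about a continuous cost $c\ge0$ on a Polish space ([17], Theorems 4.1 and 4.8). First, optimal couplings exist. Second, for every Markov kernel $Q$ and every coupling $\Upsilon$ of $\mu$ and $\mu'$,

$$\mathcal W_c(\mu Q,\mu'Q)\le\int\mathcal W_c\big(Q(u,\cdot),Q(u',\cdot)\big)\,d\Upsilon. \tag{7.1}$$

THEOREM 7.1 (Uniqueness). *Let $N$ be any compact target, let $\gamma>0$, and assume Conditions A. Then each $\mathcal X_\alpha$ carries at most one invariant probability measure for* (1.1).

PROOF. Choose $T$ and $d$ as in Lemma 6.1, and put $Q=\mathcal P_T$. By Lemmas 6.1 and 6.2,

$$\mathcal W_d\big(Q(u,\cdot),Q(u',\cdot)\big)<d(u,u')\qquad\text{for all }u\ne u'\text{ in }\mathcal X_\alpha.$$

Let $\mu,\mu'$ be $Q$-invariant, and let $\Upsilon$ be an optimal coupling. Unless $\Upsilon$ is concentrated on the diagonal, (7.1) gives $\mathcal W_d(\mu,\mu')<\mathcal W_d(\mu,\mu')$. Hence $\mu=\mu'$. □

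THEOREM 7.2 (Existence and exponential mixing). *Let $N$ have positive Ricci curvature or nonpositive sectional curvature. Let $\gamma>0$ and assume Conditions A. Then each $\mathcal X_\alpha$ carries exactly one invariant probability measure $\mu_\alpha$, and*

$$\int\big(e^{\varkappa E(u)}+\|u\|_{\mathcal H^2}^2\big)\,\mu_\alpha(du)<\infty,\qquad\varkappa=\gamma/8\Sigma.$$

*There are $C,c>0$ such that, for all $u_0\in\mathcal X_\alpha$ and $t\ge0$,*

$$\Big|\mathbb Ef(u(t))-\int f\,d\mu_\alpha\Big|\le Ce^{-ct}\,e^{\varkappa E(u_0)/2}\big(1+\|u_0\|_{\mathcal H^2}\big)^3 \tag{7.2}$$

*whenever $|f(u)-f(u')|\le\min\{1,\|u-u'\|_{H^1\times L^2}\}$. The invariant probability measures on $\mathcal X$ are exactly the countable convex combinations of the $\mu_\alpha$.*

PROOF. Fix $T$ large enough for both Theorem 5.1 and Lemma 6.1, and put $Q=\mathcal P_T$. In the $\mathcal H^{7/4}$ topology, $Q$ is Feller and the sublevel sets of $V$ in $\mathcal X_\alpha$ are compact. The Borel sets are the same as for the $\mathcal H^2$ topology. By (5.1) and the Krylov–Bogoliubov argument, there is a $Q$-invariant measure $\mu_\alpha$ with $\int V\,d\mu_\alpha<\infty$.

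The proof of Theorem 7.1 shows that it is the only $Q$-invariant measure on $\mathcal X_\alpha$. Since $\mu_\alpha\mathcal P_t$ is also $Q$-invariant, $\mu_\alpha$ is invariant for all $t$.

For the rate we follow [13], Theorem 4.8. Let $\mathcal S=V(u)+V(u')$ and $\tilde d=\{d\,(1+\vartheta\mathcal S)\}^{1/2}$, where $\vartheta>0$. The Cauchy–Schwarz inequality and (5.1) give

$$\mathcal W_{\tilde d}\big(Q(u,\cdot),Q(u',\cdot)\big)^2\le\mathcal W_d\big(Q(u,\cdot),Q(u',\cdot)\big)\big(1+\tfrac12\vartheta\mathcal S+2\vartheta K_0\big).$$

The right side is at most $\tilde d(u,u')^2$ times the following factor:

- $\frac12(1+2\vartheta K_0)$ if $d(u,u')<1$, by Lemma 6.1;
- $(1+6\vartheta K_0)/(1+8\vartheta K_0)$ if $d(u,u')=1$ and $\mathcal S\ge8K_0$;
- $(1-p_*)(1+2\vartheta K_0)$ if $d(u,u')=1$ and $\mathcal S<8K_0$, by Lemma 6.2.

For small $\vartheta$, all three factors are less than one. By (7.1), $Q$ then contracts $\mathcal W_{\tilde d}$ by a factor $\rho<1$. Write $t=jT+s$ with $0\le s<T$. Using (5.1) again,

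$$\mathcal W_{\tilde d}\big(\mathcal P_t(u_0,\cdot),\mu_\alpha\big)\le\rho^j\,\mathcal W_{\tilde d}\big(\mathcal P_s(u_0,\cdot),\mu_\alpha\big)\le C\rho^jV(u_0)^{1/2}.$$

Since $\min\{1,\|u-u'\|_{H^1\times L^2}\}\le Cd\le C\tilde d$, this proves (7.2). The last assertion holds because the sets $\mathcal X_\alpha$ form a countable invariant partition of $\mathcal X$. □

**8. Examples.** In both examples we may take $\sigma_j=\sigma(1+\omega_j^2)^{-3/2}$ with any $\sigma>0$.

EXAMPLE 1. For $N=S^n$ with $n\ge2$, equation (1.1) is the damped and randomly forced nonlinear sigma model

$$\phi_{tt}-\phi_{xx}+\gamma\phi_t=\big(|\phi_x|^2-|\phi_t|^2\big)\phi+\dot W-(\phi\cdot\dot W)\phi.$$

There is only one homotopy class. For all $\gamma,\sigma>0$, the equation therefore has a unique invariant measure, which is exponentially mixing. By Theorem 5.1, $\limsup_{t\to\infty}\mathbb EE(t)$ is bounded by a constant independent of the initial state. The great circles of Section 1 show that this fails for $\sigma=0$.

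EXAMPLE 2. The group $SO(3)$ with a bi-invariant metric satisfies (G1) and has two free homotopy classes of loops. Hence (1.1) has exactly two ergodic invariant measures. A closed hyperbolic manifold satisfies (G2). Its ergodic invariant measures correspond one-to-one to the conjugacy classes of its fundamental group, and each is exponentially mixing.

## APPENDIX

PROOF OF LEMMA 3.1. First ignore the constraint, and use the unknowns $\phi$ and $v^\circ=v-P(\phi)W$. Then (3.2) is the linear wave system with the source

$$\big(P(\phi)W,\ \ \mathbf n-\gamma v-\nabla P(\phi)[v]W\big).$$

For $3/2<s\le2$, the space $H^{s-1}$ is an algebra. So the source is Lipschitz on bounded sets as a map from $\mathcal H^s\times H^2$ to $\mathcal H^s$. The contraction principle gives a unique maximal solution, which continues as long as its norm stays bounded. It depends continuously on $(u_0,W)$ on compact subintervals of its lifespan. The same argument allows an additional force $P(\phi)f$ with $f\in L^1_{\rm loc}([0,\infty);H^1)$, with continuous dependence on $f$.

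Suppose that $W$ is smooth, and put $w=\phi-\varpi(\phi)$. Then

$$w_{tt}-w_{xx}+\gamma w_t=-P(\phi)\mathbf n+(I-P(\phi))P(\phi)W_t.$$

The right side vanishes when $\phi\in N$ and $\phi_t,\phi_x$ are tangent. While $\phi$ stays near $N$ and its first derivatives are bounded, the right side is therefore $O(|w|+|w_t|+|w_x|)$. The initial data of $w$ vanish, so the energy inequality gives $w\equiv0$. By continuity in $W$, the constraint holds for every path. The homotopy class is preserved because $\phi$ is continuous in time.

Finally, inequality (3.5) and its counterpart for $b$ hold throughout the lifespan, on successive intervals of length at most one. By Gronwall's lemma, $B$ is bounded on bounded time intervals. When $B$ and $\|W\|_{H^2}$ are bounded, the $\mathcal H^2$ norm of the source is at most $C(1+\|(\phi,v^\circ)\|_{\mathcal H^2})$. A second application of Gronwall's lemma shows that the solution is global. □
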